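\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,slashed,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}_\Sigma}
\newcommand{\cL}{\mathcal{L}_\Sigma}
\newcommand{\Lo}{\mathbf{L}}
\newcommand{\Up}{\mathbf{U}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
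\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Non-oscillation for slowly converging evolution equations]{Non-oscillation and Arnold's conjecture for slowly converging evolution equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of Simon's elliptic and parabolic evolution equations that converge to an equilibrium more slowly than exponentially. We prove that every smooth functional of such a solution and its time derivatives either decays faster than every power of $t$, or is eventually of one sign and regularly varying. This gives a complete asymptotic expansion, which may be differentiated term by term, and proves Arnold's conjecture on the limit of tangents for these solutions. Examples show that the exception for super-polynomial decay can be neither removed nor narrowed.
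\end{abstract}
\maketitle

\section{Introduction}

After a change of variables, many questions about singularities in geometric variational problems concern the large time behavior of solutions to
\begin{equation}\label{equ:e}
u''-mu'+\cM u=N_1(u)
\end{equation}
or
\begin{equation}\label{equ:p}
u'-\cM u=N_2(u)
\end{equation}
on a half cylinder over a closed manifold $\Sigma$. Here $m\neq0$, $\cM$ is the negative gradient of an analytic elliptic functional, and $N_1,N_2$ are perturbations described in Section~\ref{sec:pre}. Minimal submanifolds and harmonic maps near an isolated singularity lead to \eqref{equ:e}. Mean curvature flow near a closed minimal submanifold, or its rescaling near a closed shrinker, leads to \eqref{equ:p}. Simon \cite{Sim} proved that the limit is unique. We take it to be $0$ and ask how it is approached.

\bigskip

The difficult case is that of solutions which do not decay exponentially. Adams-Simon \cite{AS} and Carlotto-Chodosh-Rubinstein \cite{CCR} constructed such solutions, and Carducci-Tortone \cite{CT} recently determined exactly when they exist. Choi-Hung \cite{CH1} proved a dichotomy for their decay rate and found the limiting direction in one of the two alternatives. In \cite{CH2} they obtained the leading term in all cases:
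\begin{equation}\label{equ:lead}
u(t)=\beta t^{-\gamma}w+o(t^{-\gamma}),
\end{equation}
where $\beta>0$, $\gamma>0$ is rational, and $w$ is a unit Jacobi field. This formula says nothing about the next term. It also cannot be differentiated without further argument, since it allows the solution to make infinitely many small, fast jumps.

\bigskip

For a convergent trajectory of an analytic gradient flow on $\R^J$ there are three classical conjectures of increasing strength. Thom's conjecture, proved by Kurdyka-Mostowski-Parusi\'nski \cite{KMP}, asserts that the secants converge. Arnold's conjecture \cite{Arn} asserts that the unit tangents converge. The non-oscillation conjecture of Moussu and Kurdyka \cite[\S2]{KMP} asserts that every analytic function eventually has constant sign along the trajectory. Ding \cite{Ding} has now proved the last, and with it Arnold's conjecture in finite dimensions. Do-Jentzen-Kuckuck \cite{DJK2} extended this to definable potentials. Earlier, Colding-Minicozzi \cite{CM} had treated the gradient lines of a $C^2$ arrival time. For \eqref{equ:e} and \eqref{equ:p}, the formula \eqref{equ:lead} is the analogue of Thom's conjecture. To our knowledge the two stronger statements have remained open for these equations.

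\bigskip

We settle both for slowly decaying solutions in this class. Theorem~\ref{thm:nonosc} shows that a smooth functional of the solution cannot oscillate unless it decays faster than every power of $t$. Theorem~\ref{thm:exp} continues \eqref{equ:lead} to an expansion of all orders. Theorem~\ref{thm:arnold} shows that \eqref{equ:lead} may be differentiated any number of times, which proves Arnold's conjecture. No non-degeneracy is assumed. The literal non-oscillation conjecture, on the other hand, is false for \eqref{equ:e} and \eqref{equ:p}, even with polynomial data. Proposition~\ref{pro:sharp} shows this, and shows that the threshold in Theorem~\ref{thm:nonosc} is optimal.

\bigskip

The proof has two parts. First we show that, to every finite order, the solution is determined by its projection $x(t)$ to the Jacobi fields, and that
\begin{equation}\label{equ:red}
\G_N(x)x'+\nabla f_N(x)=O(t^{-N}),\qquad \G_N(0)=\Id .
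\end{equation}
This is in the spirit of the approximation of center manifolds \cite{Carr}; see \cite{Li} for finite order reductions of slow Ricci flows. The matrix $\G_N$ need not be symmetric, and \eqref{equ:red} holds only up to an error. Either defect can cause oscillation, so the theorems of \cite{Ding,DJK2} do not apply.

The second part is a non-oscillation theorem for \eqref{equ:red}. Its architecture is Ding's. We owe to \cite{Ding} the choice of a graph of least dimension, the distinction between balls and spheres around it, the cancellation of mixed terms in the metric, and the idea of extending one-way energy levels from spheres into balls. The change of energy variable goes back to Kurdyka \cite{Kur} and was used on spheres in \cite{DJK1}. What we add is a form of the argument that tolerates both defects. We use oblique fibers adapted to $\G_N$, and we show that the remaining errors are integrable at polynomial scales. The argument is given in full and uses no result of these three papers.

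\bigskip

Section~\ref{sec:pre} contains the setting and the main results. Section~\ref{sec:slow} derives \eqref{equ:red}. In Section~\ref{sec:grad} we state the finite-dimensional theorem and deduce the main results from it. That theorem is proved in Sections~\ref{sec:frames} and \ref{sec:normal}. Appendix~\ref{sec:A} contains two auxiliary lemmas and Appendix~\ref{sec:B} contains the examples.

\section{Preliminary}\label{sec:pre}

Our setting is that of \cite{CH1}. Let $\Sigma$ be a closed Riemannian manifold of dimension $n$ with a smooth positive measure $d\mu$. Let $\V$ be a Euclidean vector bundle over $\Sigma$ with a metric connection $\slashed\nabla$. Consider
\[
\mathcal F_\Sigma(u)=\int_\Sigma F(\omega,u,\slashed\nabla u)\,d\mu ,
\]
where $F$ is smooth, is analytic in the fiber variables uniformly in $\omega$, and satisfies the Legendre-Hadamard condition along the zero section. Let $\cM$ be the negative $L^2$ gradient of $\mathcal F_\Sigma$. We assume $\cM(0)=0$. The linearization $\cL$ of $\cM$ at $0$ is elliptic and self-adjoint, and its eigenvalues $\lambda_i$ tend to $-\infty$. The perturbations are
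\begin{equation}\label{equ:N}
N_1(u)=a_1\cdot(u'',\slashed\nabla u')+a_2\cdot u'+a_3\cdot\cM(u),\qquad N_2(u)=b_1\cdot\cM(u).
\end{equation}
The coefficients $a_i(\omega,u,\slashed\nabla u,u')$ and $b_1(\omega,u,\slashed\nabla u)$ are smooth and vanish when all arguments other than $\omega$ vanish. They are not assumed to be analytic or symmetric. When \eqref{equ:p} is under discussion we put $m=1$.

We identify $\ker\cL$ isometrically with $\R^J$ and write $\Pi^T,\Pi^\perp$ for the $L^2$ projections to it and to its complement. We recall the following from \cite[Proposition 2.1]{CH1}.

\begin{proposition}[Lyapunov-Schmidt reduction]\label{pro:LS}
There is a map $H$ from a neighborhood of $0\in\R^J$ to the smooth sections orthogonal to $\ker\cL$, analytic into every H\"older space, with $H(0)=0$, $DH(0)=0$ and
\[
\cM(x+H(x))=-\nabla f(x),\qquad f(x):=\mathcal F_\Sigma(x+H(x)).
\]
Moreover $\nabla f(0)=0$ and $\nabla^2f(0)=0$.
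\end{proposition}

Solutions are smooth and defined on $\Sigma\times[1,\infty)$. A solution is \emph{decaying} if $\|u\|_{C^1}+\|u'\|_{C^0}\to0$ in the case \eqref{equ:e}, and if $\|u\|_{H^{n+4}}\to0$ in the case \eqref{equ:p}. It is \emph{slowly decaying} if, in addition, it does not decay exponentially. Our starting point is the following result.

\begin{theorem}[Choi-Hung {\cite[Theorems 2.3, 2.4 and 2.6]{CH2}}]\label{thm:CH}
If $u$ is a slowly decaying solution to \eqref{equ:e} or \eqref{equ:p}, there are a rational $\gamma\in(0,1]$, a number $\beta>0$ and a unit $w\in\ker\cL$ such that $t^\gamma u(t)\to\beta w$ in $C^\infty(\Sigma;\V)$. If $u$ is a nonzero exponentially decaying solution to \eqref{equ:p}, then $e^{-\lambda t}u(t)\to\beta w$ in $C^\infty(\Sigma;\V)$ for some $\beta>0$ and a unit eigensection $w$ with eigenvalue $\lambda<0$.
\end{theorem}

\begin{definition}
A function of $t$ is \emph{flat} if it is $O(t^{-N})$ for every $N$. An \emph{observable} of $u$ is a function of the form
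\[
\phi(t)=\Phi\big(u(t),\partial_tu(t),\dots,\partial_t^ju(t),1/t\big)
\]
for large $t$, where $j,s\ge0$ and $\Phi$ is a real $C^\infty$ function near the origin of $C^s(\Sigma;\V)^{j+1}\times\R$.
\end{definition}

Examples are $\mathcal F_\Sigma(u)$, $\|u'\|_{H^s}^2$, Fourier coefficients of $u$, and components of $u$ or its derivatives at a point. Observables form an algebra which is closed under $d/dt$. Write $(\alpha)_j=\alpha(\alpha+1)\cdots(\alpha+j-1)$, with $(\alpha)_0=1$. In the next three theorems, $u$ is a slowly decaying solution to \eqref{equ:e} or \eqref{equ:p}, and $\gamma,\beta,w$ are given by Theorem~\ref{thm:CH}.

\begin{theorem}[non-oscillation to all orders]\label{thm:nonosc}
Every observable $\phi$ of $u$ satisfies one of the following alternatives.
\begin{enumerate}
\item The function $\phi$ and all its derivatives are flat.
\item The function $\phi$ has no zeros for large $t$, and there is an exponent $\alpha\in[0,\infty)$ such that
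\[
|\phi(t)|=t^{-\alpha+o(1)}\qquad\text{and}\qquad\lim_{t\to\infty}\frac{t^j\phi^{(j)}(t)}{\phi(t)}=(-1)^j(\alpha)_j\quad\text{for all }j\ge0 .
\]
\end{enumerate}
In particular, $\phi$ is eventually strictly monotone unless it differs from its limit by a flat function.
\end{theorem}

\begin{theorem}[complete expansion]\label{thm:exp}
There is a finite or infinite $L^2$-orthonormal sequence of smooth sections $w_1=w,w_2,\dots$ with the following properties. The coefficients $r_i(t)=\langle u(t),w_i\rangle_{L^2}$ are eventually positive and satisfy Theorem~\ref{thm:nonosc}(2) with exponents $\gamma=\alpha_1\le\alpha_2\le\cdots$. We have $r_{i+1}=o(r_i)$, and for all $i,j,s\ge0$,
\begin{equation}\label{equ:exp}
t^j\Big\|\partial_t^j\Big(u-\sum_{k\le i}r_kw_k\Big)\Big\|_{C^s(\Sigma)}=O(r_{i+1}).
\end{equation}
If the sequence is infinite, then $\alpha_i\to\infty$. If it ends at $w_i$, then the left side of \eqref{equ:exp} is flat.
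\end{theorem}

\begin{theorem}[limit of tangents]\label{thm:arnold}
For every $j\ge0$,
\[
\lim_{t\to\infty}t^{\gamma+j}\,\partial_t^ju(t)=(-1)^j(\gamma)_j\,\beta w\quad\text{in }C^\infty(\Sigma;\V).
\]
Moreover, a tail of the curve $\partial_t^ju/\|\partial_t^ju\|_{L^2}$ has finite length in $C^s(\Sigma;\V)$ for every $s$.
\end{theorem}

\begin{corollary}[Arnold's conjecture for the parabolic equation]\label{cor:arnold}
For every nonzero decaying solution to \eqref{equ:p}, the unit tangent $u'/\|u'\|_{L^2}$ converges in $C^\infty(\Sigma;\V)$. Its limit is $-\lim u/\|u\|_{L^2}$.
\end{corollary}

\begin{proposition}[optimality]\label{pro:sharp}
Let $\Sigma$ be a circle and $\V$ a trivial bundle.
\begin{enumerate}
\item There are an equation \eqref{equ:p} with polynomial $F$ and $b_1$, and an equation \eqref{equ:e} with polynomial $F$ and $N_1=0$, each having a slowly decaying solution one of whose components changes sign at arbitrarily large times.
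\item For every positive flat function $\vartheta$, some equation \eqref{equ:p} has a slowly decaying solution one of whose components equals $(-1)^j\vartheta(2^j)$ at $t=2^j$ for all $j\ge1$.
\end{enumerate}
\end{proposition}

\begin{remark}\label{rmk}\hfill
\begin{enumerate}
\item By \cite[Appendix B]{CH1}, the results apply to the mean curvature flow and the rescaled mean curvature flow converging to a closed stationary solution.
\item The $r_i$ need not be asymptotic to powers of $t$. In Appendix~\ref{sec:B} we give an example with $r_2/r_1\sim(\log t)^{-1/2}$.
\item Analyticity enters only through Theorem~\ref{thm:CH}. For smooth $F$, the same proof gives Theorem~\ref{thm:nonosc} for every solution whose derivatives of all orders are $O(t^{-\gamma})$ for one $\gamma>0$.
\item We do not decide whether a flat observable with analytic $\Phi$ can oscillate in the special case of \eqref{equ:p} with $N_2=0$.
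\end{enumerate}
\end{remark}

\section{Slowly decaying solutions}\label{sec:slow}

Let $u$ be a slowly decaying solution and put
\[
x=\Pi^Tu\in\R^J,\qquad\tilde u=u-x-H(x).
\]
For a time-dependent section $y$ of any bundle over $\Sigma$, we write $y=O_N$ if
\[
\|\partial_t^jy(t)\|_{C^s(\Sigma)}=O(t^{-\gamma(N+j)})\quad\text{for all }j,s\ge0 .
\]
Thus $\partial_tO_N=O_{N+1}$ and $O_N\cdot O_{N'}=O_{N+N'}$. The goal of this section is the following.

\begin{proposition}[reduction to all orders]\label{pro:red}
For every $N$ there are a polynomial map $U_N:\R^J\to C^\infty(\Sigma;\V)$ and a polynomial matrix $A_N$ with $A_N(0)=\Id$ such that
\[
u=U_N(x)+O_N,\qquad mx'=-A_N(x)\nabla f(x)+O_N .
\]
\end{proposition}

\begin{lemma}\label{lem:O1}
We have $u=O_1$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:CH}, all spatial derivatives of $u$ are $O(t^{-\gamma})$. The same holds for all space-time derivatives. This follows from the equation in the parabolic case, and from interior estimates \cite[Lemma A.3]{CH1} in the elliptic case.

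Write the equation as $\mathcal Du=E(u)$, where $\mathcal D$ is $\partial_t^2-m\partial_t+\cL$ or $\partial_t-\cL$. Then $E(u)$ is a smooth function of the space-time $2$-jet of $u$ which vanishes to second order at the zero jet. Suppose that, for each $i\le j$, the section $\partial_t^iu$ and all its derivatives are $O(t^{-\gamma(i+1)})$. By the Leibniz rule, $\partial_t^jE(u)$ and all its derivatives are $O(t^{-\gamma(j+2)})$. Lemma~\ref{lem:linear}, applied to $\partial_t^ju$, gives the same bound for $\partial_t^{j+1}u$. Induction on $j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:red}]
Let $\fM_N$ be the class of sections $B(x)\nabla f(x)+O_N$, where $B$ is a polynomial whose coefficients are linear maps from $\R^J$ to smooth sections. Let $\fM_N^0$ be the subclass in which one can take $B(0)=0$. We prove by induction that
\begin{equation}\label{equ:ind}
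mx'+\nabla f(x)\in\fM^0_N,\qquad\tilde u\in\fM_N^0 .
\end{equation}
For $N=1$ this follows from Lemma~\ref{lem:O1}. Assume it for $N$, so that $x',\tilde u\in\fM_N$.

Call a section \emph{small} if it agrees up to $O_N$ with a polynomial in $x$ without constant term. Elements of $\fM_N$ are small, and so is $x+H(x)$. By Taylor's formula, a smooth function of $\omega$ and of small sections is small if it vanishes when those sections vanish. The product of a small section and an element of $\fM_N$ lies in $\fM^0_{N+1}$. Since $\nabla f$ vanishes to second order, $D(B\nabla f)(x)$ is small. As $x'\in\fM_N$, it follows that
\[
\partial_t\fM_N\subset\fM^0_{N+1}.
\]
Therefore $u'=x'+DH(x)x'+\tilde u'$ lies in $\fM_N$, while $u''$, $\tilde u'$ and $DH(x)x'$ lie in $\fM^0_{N+1}$.

By Proposition~\ref{pro:LS},
\[
\cM(u)=-\nabla f(x)+\cL\tilde u+\mathcal R,\qquad\mathcal R=\int_0^1\big(D\cM(x+H(x)+\theta\tilde u)-\cL\big)\tilde u\,d\theta .
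\]
The remainder $\mathcal R$ is linear in $\tilde u,\slashed\nabla\tilde u,\slashed\nabla^2\tilde u$ with small coefficients. Hence $\mathcal R\in\fM^0_{N+1}$ and $\cM(u)\in\fM_N$. The coefficients in \eqref{equ:N} are small, so $N_1(u)$, respectively $N_2(u)$, lies in $\fM^0_{N+1}$. Either equation now gives
\[
mx'+\nabla f(x)-\cL\tilde u\in\fM^0_{N+1}.
\]
Apply $\Pi^T$ and $\cL^{-1}\Pi^\perp$, both of which preserve $\fM^0_{N+1}$. This proves \eqref{equ:ind} for $N+1$. The proposition follows from \eqref{equ:ind} and the Taylor expansions of $H$ and $f$.
\end{proof}

\section{Gradient flow}\label{sec:grad}

The main results rest on the following theorem about curves in Euclidean space.

\begin{theorem}\label{thm:flow}
Let $x:[t_0,\infty)\to\R^J$ be a $C^1$ curve with $x=O(t^{-\gamma})$ for some $\gamma\in(0,1]$. Suppose that for every $N$ there are a polynomial $f_N$ and a polynomial matrix $\G_N$, not necessarily symmetric, such that
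\[
\G_N(0)=\Id,\qquad\G_N(x)x'+\nabla f_N(x)=O(t^{-N}).
\]
Then for every polynomial $Q$, the function $Q(x(t),1/t)$ is either flat or nonzero for all large $t$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:nonosc}]
By Proposition~\ref{pro:red}, Theorem~\ref{thm:flow} applies to $x=\Pi^Tu$. For $\G_N$ and $f_N$ take Taylor polynomials of high degree of $A_{N'}^{-1}$ and $f/m$, with $N'$ large. Differentiating $u=U_N(x)+O_N$ and substituting for $x'$, we see that each $\partial_t^ju$ is a polynomial in $x$ up to $O_N$. By Taylor's formula, for each observable $\phi$ and each $N$ there is a polynomial $Q$ with $\phi=Q(x,1/t)+O(t^{-N})$.

Suppose $\phi$ is not flat. Then $|\phi(t_j)|\ge t_j^{-M}$ for an integer $M$ and a sequence $t_j\to\infty$. Take $N=M+2$. The function $Q(x,1/t)^2-t^{-2M-2}$ is at least $t_j^{-2M}/2$ at $t_j$ for large $j$. By Theorem~\ref{thm:flow} it is eventually positive, so $|\phi|\ge t^{-M-1}/2$ for large $t$. We have shown that
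\begin{equation}\label{equ:dich}
\text{every observable is flat, or is eventually bounded below in modulus by a power of }t.
\end{equation}

If $\phi$ is flat, so is $\phi'$. Otherwise $\phi'$ would have one sign, and $|\phi(t)|=\int_t^\infty|\phi'|$ would not be flat. This gives (1).

Let $\phi$ be non-flat. For each real $\alpha$, apply \eqref{equ:dich} to $\phi'+\alpha\phi/t$. We find that $t\phi'/\phi+\alpha$ tends to zero or eventually has one sign. Hence $t\phi'/\phi$ has a limit in $[-\infty,\infty]$. Since $\phi$ is bounded above, and below by a power of $t$, the limit is $-\alpha$ for some $\alpha\in[0,\infty)$. Integration gives $|\phi|=t^{-\alpha+o(1)}$. If $\alpha>0$, then $\phi'$ is an observable with exponent $\alpha+1$, and (2) follows by iteration. If $\alpha=0$, then $\phi'$ is flat or has exponent at least $1$. In either case $t^j\phi^{(j)}=O(t|\phi'|)+o(\phi)=o(\phi)$ for $j\ge1$. The last assertion follows by applying the dichotomy to $\phi'$.
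\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
By Proposition~\ref{pro:red}, for each $N$ there is a finite-dimensional space $V_N$ of smooth sections such that the component of $u$ orthogonal to $V_N$ is $O(t^{-N})$ with all derivatives. Suppose $w_1,\dots,w_i$ have been chosen, where $i\ge0$, and put $y=u-\sum_{k\le i}r_kw_k$. Let $\{e\}$ be an orthonormal basis of $V_N+\operatorname{span}(w_1,\dots,w_i)$. Then $y_e=\langle y,e\rangle_{L^2}$ is an observable, and $y-\sum y_ee$ is $O(t^{-N})$ with all derivatives. Theorem~\ref{thm:nonosc} gives
\begin{equation}\label{equ:y}
t^j\|\partial_t^jy\|_{C^s}\le C\|y\|_{L^2}+O(t^{j-N}).
\end{equation}
If the observable $\|y\|^2_{L^2}$ is flat, then the left side is flat and we stop.

Otherwise $\|y\|_{L^2}$ is bounded below by a power of $t$. The function $y_e/\|y\|_{L^2}$ is bounded, and its derivative is an observable divided by $\|y\|_{L^2}^3$. This derivative is flat or eventually of one sign, so it is integrable. Taking $N$ large, we conclude that a tail of $y/\|y\|_{L^2}$ has finite length in every $C^s$. Let $w_{i+1}$ be its limit. This is a smooth unit section orthogonal to $w_1,\dots,w_i$. We have $r_{i+1}\sim\|y\|_{L^2}$ and $\|y-r_{i+1}w_{i+1}\|_{L^2}=o(r_{i+1})$. Thus \eqref{equ:y} gives \eqref{equ:exp}, and the next coefficient is $o(r_{i+1})$. Theorem~\ref{thm:CH} gives $w_1=w$ and $r_1\sim\beta t^{-\gamma}$.

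Finally, if $w_1,\dots,w_i\in V_N$ and $\alpha_{i+1}<N$, then the component of $y$ orthogonal to $V_N$ is $o(\|y\|_{L^2})$. Hence $w_{i+1}\in V_N$. So at most $\dim V_N$ exponents are less than $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arnold} and Corollary~\ref{cor:arnold}]
By \eqref{equ:exp}, $\partial_t^ju=r_1^{(j)}w+o(t^{-j}r_1)$ in every $C^s$. By Theorem~\ref{thm:nonosc}, $r_1^{(j)}\sim(-1)^j(\gamma)_j\beta t^{-\gamma-j}$. This gives the limit. In particular $\|\partial_t^ju\|_{L^2}$ is not flat, and the finite length argument in the preceding proof applies to $y=\partial_t^ju$.

It remains to treat an exponentially decaying solution to \eqref{equ:p}. Since $u'-\cL u$ is quadratic in $u$, Theorem~\ref{thm:CH} gives $e^{-\lambda t}u'\to\lambda\beta w$ in $C^\infty$, and $\lambda<0$.
\end{proof}

\section{Moving frames}\label{sec:frames}

In this section $f$ is a polynomial on $\R^d$, $\G$ is a polynomial matrix with $\G(0)=\Id$, and $N_0$ is a positive integer. We estimate an approximate solution of $\G(x)x'=-\nabla f(x)$ relative to a moving ball.

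\subsection{Germs}
Sets and functions are semialgebraic, except for curves in $t$, sequences, and sets of times. We use quantifier elimination, semialgebraic choice, smooth cell decomposition, and $\dim(\overline A\setminus A)<\dim A$; see \cite{BCR,vdD}.

An ultrafilter $\fq$ of semialgebraic subsets of $\R^e$ is \emph{generic} if it contains no set of dimension less than $e$. Then every member contains an open member, and every function is smooth on some open member. We write $q(t)\to\fq$ if each member contains $q(t)$ for all large $t$. The germs of functions at $\fq$ form an ordered field $\K$. An inequality between germs means an inequality on some member.

Let $\cO\subset\K$ consist of the germs bounded by a real constant, and $\fo$ of those smaller in modulus than every positive constant. Then $\cO=\R+\fo$. A \emph{module} is an $\cO$-submodule $I\subset\K$. If $|g|\le|h|$ and $h\in I$, then $g\in I$. We write $g\le h+I$ if $(g-h)^+\in I$, and we say that a vector lies in $I$ if its components do. For $\Delta\in\K$,
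\begin{equation}\label{equ:abs}
\Delta\notin I\ \Longrightarrow\ I\subset\fo\Delta,\qquad\qquad\Delta\in I+\fo\Delta\ \Longrightarrow\ \Delta\in I .
\end{equation}

A \emph{section} of a set $S\subset\R^e\times\R^{e'}$ is a germ $y$ with $(q,y(q))\in S$. By semialgebraic choice, a semialgebraic property that holds along every section holds at every point of $S$ over some member. We also need a quantitative version.

\begin{lemma}[testing on sections]\label{lem:test}
Let $I\neq\K$ be a module and $E$ a function on $S$. If $E^+\in I$ along every section, then there is $\nu\in I$ such that $E(q,y)\le\nu(q)$ at every point of $S$ over some member.
\end{lemma}
\begin{proof}
Let $\nu(q)=\sup_yE^+(q,y)$, with $\nu=0$ on empty fibers. If $\nu=\infty$ on a member, some section has $E$ larger than a given positive germ outside $I$, which is impossible. Otherwise either $\nu=0$, or some section has $E^+\ge\nu/2$. In both cases $\nu\in I$.
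\end{proof}

\subsection{The equation in a frame}

\begin{definition}\label{def:frame}
A \emph{frame} consists of a generic ultrafilter, finitely many commuting vector fields $D_i$ on one of its members, and germs $c\in\fo^d$ and $0<a\in\fo$, subject to the following conditions. Write $Dg[v]=\sum v_iD_ig$ and $\eps=|c|+a$.
\begin{enumerate}
\item[(F1)] $aD_ig\in\cO g$ for every $g\in\K$.
\item[(F2)] $|Dc[v]|+|Da[v]|$ is comparable to $|v|$, uniformly in $v$.
\item[(F3)] $\eps\le a^{1/M}$ for some positive integer $M$.
\end{enumerate}
\end{definition}

Subtracting a constant from $g$ in (F1) gives
\begin{equation}\label{equ:small}
a|Dg|\in\fo\quad\text{for all }g\in\cO .
\end{equation}
We write points as $x=c(q)+a(q)\xi$, with $\xi$ in the compact fiber
\[
Y_q=\{\xi:\ |\xi|\le2,\ \Theta_i(q,\xi)=0\text{ for all }i\},\qquad\Theta_i=\langle\G(c)D_ic,\xi\rangle+\tfrac12(|\xi|^2-1)D_ia .
\]
When $\G=\Id$, these equations say that $(|x-c|^2+a^2)/a$ is stationary along the $D_i$. Put
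\[
Z_i=\nabla_\xi\Theta_i=\G(c)D_ic+(D_ia)\xi,\qquad Z[v]=\textstyle\sum v_iZ_i .
\]
On $Y_q$ we have $|Z[v]|^2=|\G(c)Dc[v]|^2+Da[v]^2$, so the $Z_i$ are independent. Let $\Pi$ be the orthogonal projection onto their orthogonal complement, which is the tangent space of the fiber. The \emph{level} of $\xi$ is $f(x)$, and we put
\[
X=a^{-1}|\Pi\nabla f(x)| .
\]

A \emph{state} over $q$ is a triple $(\xi,v,\dot\xi)$ with $\xi\in Y_q$ such that
\begin{equation}\label{equ:state}
D\Theta_i[v]+\langle Z_i,\dot\xi\rangle=0,\qquad|\G(x)\dot x+\nabla f(x)|\le a\eps^{N_0},\qquad\text{where }\dot x:=Dc[v]+Da[v]\xi+a\dot\xi .
\end{equation}
Here $D\Theta_i$ is taken with $\xi$ fixed. We put $\dot f=\langle\nabla f(x),\dot x\rangle$. The states form a semialgebraic set. A \emph{motion} is a $C^1$ arc $(q(t),\xi(t))$ such that $q'=\sum v_iD_i$ and $(\xi,v,\xi')$ is a state over $q(t)$ at every time. Along a motion, $\dot x$ and $\dot f$ are the time derivatives of $x$ and $f(x)$.

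For a vector of germs $v$, let $I(v)$ be the module generated by $\eps^{N_0}$ and all $Dg[v]$ with $g\in\cO$. One should think of its elements as integrable in time. Each of them is bounded in modulus by $Dg[v]+C\eps^{N_0}$ for a single $g\in\cO$, since we may choose the signs of finitely many generators and add. By \eqref{equ:small}, $I(v)\neq\K$ and
\begin{equation}\label{equ:II}
I(v')\subset I(v)+\fo\,|v-v'|/a .
\end{equation}
The bilinear form
\[
\B(v,v')=\langle\G(c)Dc[v],Dc[v']\rangle+Da[v]\,Da[v']
\]
is bounded and uniformly coercive. For $\sigma\in\K$, define $v_\sigma$ by $\B(v_\sigma,\cdot)=-D\sigma$, and put $I_\sigma=I(v_\sigma)$. By (F1) and \eqref{equ:II},
\begin{equation}\label{equ:sig}
|v_\sigma-v_{\sigma'}|/a\in\cO\,|\sigma-\sigma'|/a^2,\qquad I_{\sigma'}\subset I_\sigma+\fo\,|\sigma-\sigma'|/a^2 .
\end{equation}

\begin{lemma}[velocity estimates]\label{lem:vel}
Let $(\xi,v,\dot\xi)$ be a section of the set of states, with level $s\in\K$. For $\sigma\in\K$ put $\Delta=|s-\sigma|/a^2$ and $\cJ=I_\sigma+\fo(X+\Delta)$. Then
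\begin{equation}\label{equ:vel}
I(v)\subset\cJ,\qquad|\dot\xi|\le X+\cJ,\qquad\dot f-Ds[v]\in a^2X(-X+\cJ).
\end{equation}
Moreover, there are a function $\tilde v(q,\xi)$ and a constant $C_0$, both independent of the section, such that
\begin{equation}\label{equ:vt}
|v-\tilde v|/a\le C_0X+\cJ,\qquad|\tilde v-v_\sigma|/a\in\cO(X+\Delta).
\end{equation}
\end{lemma}
\begin{proof}
Regard $x=c+a\xi$ as a germ, so that $s=f(x)$. The germs $\xi,c,a,D_ic,D_ia$ and $a^{1/M}$ are bounded. Hence, by (F2) and (F3),
\begin{equation}\label{equ:inI}
v,\quad D\xi[v],\quad D(D_ic)[v],\quad D(D_ia)[v],\quad\eps\,Da[v]/a\qquad\text{all lie in }I(v).
\end{equation}
Put $\zeta=\dot\xi-D\xi[v]$. Differentiating $\Theta_i=0$ along the section and comparing with \eqref{equ:state} gives $\Pi\zeta=\zeta$. Also $\dot x=Dx[v]+a\zeta$. Since $\G(x)-\G(c)=O(a)$ and $\G(x)-\Id=O(\eps)$, \eqref{equ:inI} shows that $\G(x)Dx[v]-Z[v]\in aI(v)$. Thus
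\begin{equation}\label{equ:star}
Z[v]+a\G(x)\zeta+\nabla f(x)\in aI(v).
\end{equation}
Applying $\Pi$ gives $\zeta+a^{-1}\Pi\nabla f\in I(v)+\fo|\zeta|$. Hence $|\zeta|\le2X+I(v)$ and
\begin{equation}\label{equ:zeta}
\zeta+a^{-1}\Pi\nabla f\in I(v)+\fo X .
\end{equation}

Next we claim that
\begin{equation}\label{equ:ZB}
\langle Z[v],D_ix\rangle-\B(v,e_i)\in aI(v),
\end{equation}
where $e_i$ is the $i$th basis vector. The fiber equations give $\langle\G(c)D_jc,\xi\rangle=\frac12(1-|\xi|^2)D_ja$. The same formula holds for $\langle D_jc,\xi\rangle$ with an error $O(\eps)$. Expanding, we obtain
\[
\langle Z[v],D_ic+(D_ia)\xi\rangle=\B(v,e_i)+O(\eps|Da[v]|).
\]
Differentiating $\Theta_j=0$ along $D_i$ and using $D_iD_j=D_jD_i$, we also obtain
\[
\langle Z[v],D_i\xi\rangle=-\big\langle D_i(\G(c))Dc[v]+\G(c)D(D_ic)[v],\,\xi\big\rangle-\tfrac12(|\xi|^2-1)D(D_ia)[v].
\]
These two identities and \eqref{equ:inI} prove \eqref{equ:ZB}.

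Put $\mathsf h_i=D_ix-a\Pi D_i\xi$. The vector $(\Id-\Pi)D_i\xi$ is determined by the equations $\langle Z_j,D_i\xi\rangle=-D_i\Theta_j$. So $\mathsf h_i$ is a function of $(q,\xi)$ which does not depend on the section. By \eqref{equ:small}, it is bounded by a constant that does not depend on the section either. Define $\tilde v$ by $\B(\tilde v,e_i)=-\langle\nabla f(x),\mathsf h_i\rangle$. Pair \eqref{equ:star} with $\mathsf h_i$, and use \eqref{equ:ZB} and $\Pi Z[v]=0$. This gives
\[
|v-\tilde v|/a\le C_0X+I(v).
\]
Since $D_is=\langle\nabla f,\mathsf h_i\rangle+a\langle\Pi\nabla f,D_i\xi\rangle$, \eqref{equ:small} gives $|\tilde v-v_s|/a\in\fo X$. Together with \eqref{equ:sig}, this proves the second part of \eqref{equ:vt}.

Let $E=|v-v_\sigma|/a$. By these estimates and \eqref{equ:II},
\[
E\in I(v)+\cO(X+\Delta)\subset I_\sigma+\fo E+\cO(X+\Delta).
\]
Absorbing $\fo E$ by \eqref{equ:abs} and using \eqref{equ:II} again, we get $I(v)\subset\cJ$. The remaining assertions follow from \eqref{equ:zeta}, $\dot\xi=\zeta+D\xi[v]$, and $\dot f-Ds[v]=a\langle\Pi\nabla f,\zeta\rangle$.
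\end{proof}

Call $\chi\in\K$ a \emph{barrier} if, over some member, every state of level $\chi$ satisfies $\dot f<D\chi[v]$. A motion over that member can cross the level $\chi$ only downward.

\begin{corollary}\label{cor:bar}
If $X\notin I_\chi$ along every section of $Y$ of level $\chi$, then $\chi$ is a barrier.
\end{corollary}
\begin{proof}
Take $\sigma=s=\chi$ in \eqref{equ:vel}. Then $X>0$, and $\cJ\subset\fo X$ by \eqref{equ:abs}.
\end{proof}

\subsection{Levels and length}

\begin{lemma}[exceptional levels]\label{lem:sard}
There are germs $s_1<\dots<s_p$, with $p\ge1$, and a function $\psi(q,s)\ge0$ vanishing for $s\notin[s_1,s_p]$, with the following properties over some member. The function $\Psi(q,s)=\int_{-\infty}^s\psi(q,s')\,ds'$ is semialgebraic, bounded, and $C^1$ off the graphs of the $s_i$. Every $\xi\in Y_q$ of level $s$ satisfies
\[
\min_i|s-s_i|\le Ca^2X,\qquad\text{and}\qquad a^2X\,\psi(q,s)\ge1\quad\text{if }s\notin\{s_1,\dots,s_p\}.
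\]
\end{lemma}
\begin{proof}
On each nonempty level of $Y_q$, choose semialgebraically a point $\xi^*(q,s)$ minimizing $X$. Cell decomposition gives germs $s_i$ such that, on each band between consecutive ones, either all levels are empty, or $\xi^*$ is $C^2$ and each $\partial_s\xi^*_k$ and $\partial_s^2\xi^*_k$ has constant sign. On the two unbounded bands the levels are empty. Put $\psi=\sum_k|\partial_s\xi^*_k|$ on the bands with nonempty levels, and $\psi=0$ elsewhere. On each band, $\Psi$ is a signed sum of the $\xi_k^*$ plus a function of $q$. So it is semialgebraic and bounded, and it is $C^1$ there after the member is shrunk.

The vector $\partial_s\xi^*$ is tangent to the fiber, so
\[
1=a\langle\Pi\nabla f,\partial_s\xi^*\rangle\le a^2X(\xi^*)\,\psi .
\]
On each band $|\partial_s\xi_k^*|$ is monotone and has integral at most $4$. Hence $\psi\min_i|s-s_i|\le4d$. Both inequalities follow from the minimality of $X(\xi^*)$.
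\end{proof}

Put $\Delta_i=(s_{i+1}-s_i)/a^2$, and call the $i$th gap \emph{wide} if $\Delta_i\notin I_{s_i}$. By \eqref{equ:abs} and \eqref{equ:sig}, a wide gap satisfies
\begin{equation}\label{equ:wide}
I_\sigma\subset\fo\Delta_i\quad\text{for all }\sigma\in[s_i,s_{i+1}].
\end{equation}
If the gap is not wide, the same two formulas give $I_{s_{i+1}}\subset I_{s_i}$ and $\Delta_i\in I_{s_{i+1}}$. Hence $I_{s_{i+1}}=I_{s_i}$.

Fix a real $\lambda\in(0,1)$. In each wide gap put
\begin{equation}\label{equ:chi}
\chi_i=s_i+\lambda(s_{i+1}-s_i).
\end{equation}
On this level $X\ge C^{-1}\Delta_i$, by Lemma~\ref{lem:sard}. So $\chi_i$ is a barrier, by \eqref{equ:wide} and Corollary~\ref{cor:bar}. These barriers divide the line of levels into finitely many closed intervals, which we call \emph{zones}. In each zone choose one of the $s_i$ as a \emph{reference level} $\sigma$.

Every $s_i$ in the zone has $I_{s_i}=I_\sigma$ and $|s_i-\sigma|/a^2\in I_\sigma$. The distance from a level of the zone to these $s_i$ is comparable to its distance to all the $s_i$. Thus there is $\nu_0\in I_\sigma$ such that, throughout the zone,
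\begin{equation}\label{equ:zone}
\Delta=|s-\sigma|/a^2\le CX+\nu_0 .
\end{equation}
In particular, in a zone Lemma~\ref{lem:vel} holds with $\cJ=I_\sigma+\fo X$.

\begin{proposition}[finite length]\label{pro:length}
Suppose the $D_i$ are the coordinate vector fields. There are a member $U$ and a constant $C$ such that every motion over $U$ crosses the levels $\chi_i$ only downward, and satisfies
\begin{equation}\label{equ:length}
\int\Big(|\xi'|+\frac{|q'-v_\sigma|}{a}\Big)\,dt\le C+C\int\eps^{N_0}\,dt
\end{equation}
on each compact time interval that it spends in the zone with reference level $\sigma$. Consequently, if a motion on a half line has $q(t)$ tending to the ultrafilter and $\int\eps^{N_0}dt<\infty$, then $\xi(t)$ converges.
\end{proposition}
\begin{proof}
Fix a zone and work with states in it. For a state off the exceptional levels, let $\dot\Psi=D_q\Psi[v]+\psi\dot f$. Along a section of level $s$,
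\begin{equation}\label{equ:Psi}
\dot\Psi=D\big(\Psi(\cdot,s)\big)[v]+\psi\,(\dot f-Ds[v]),
\end{equation}
where $\Psi(\cdot,s)$ is the bounded germ $q\mapsto\Psi(q,s(q))$. The first term lies in $\cJ$. Since $\psi a^2X\ge1$, \eqref{equ:vel} gives $\dot\Psi\in\psi a^2X(-X+\cJ)$. Apply Lemma~\ref{lem:test} to $\dot\Psi/(\psi a^2X)+X/2$. We obtain a positive $\mu\in I_\sigma$ such that all these states satisfy
\[
\dot\Psi\le\psi a^2X(\mu-X/2).
\]

The right side may be large when $X$ is small, so we truncate. Let
\[
\psi_1=\min\{\psi,(a^2\mu)^{-1}\},\qquad\Psi_1(q,s)=\int_{-\infty}^s\psi_1(q,s')\,ds' .
\]
The function $\Psi_1$ is semialgebraic and bounded. It is $C^1$ off finitely many graphs $\hat s_i$, among which we include the $s_i$. Comparing \eqref{equ:Psi} with the same formula for $\Psi_1$, we get, along sections off these graphs,
\[
\dot\Psi_1\le\psi_1a^2X(\mu-X/2)+\cJ .
\]
If $X\ge4\mu$, then $\psi_1a^2X\ge1$ and the first term on the right is at most $-X/4$. If $X<4\mu$, that term is at most $X<4\mu$. In both cases $\dot\Psi_1\le-X/5+I_\sigma$.

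Now consider states of level $\hat s_i$ which also satisfy $\dot f=D\hat s_i[v]$. For these, set $\dot\Psi_1=D(\Psi_1(\cdot,\hat s_i))[v]$. Along a section of such states, \eqref{equ:vel} forces $X\in I_\sigma$, and the same inequality holds. We apply Lemma~\ref{lem:test} to this inequality, to the bound on $\dot\xi$, and separately to the two parts of \eqref{equ:vt}. Using \eqref{equ:zone}, we obtain a positive $\nu\in I_\sigma$ such that, over some member, all the states considered satisfy
\begin{equation}\label{equ:unif}
\dot\Psi_1\le-X/5+\nu,\qquad|\dot\xi|+|v-v_\sigma|/a\le C(X+\nu).
\end{equation}

Choose $g\in\cO$ with $\nu\le Dg[v_\sigma]+C\eps^{N_0}$. By \eqref{equ:small} and \eqref{equ:unif}, on a smaller member $|Dg[v-v_\sigma]|\le(X+\nu)/20$. Hence
\begin{equation}\label{equ:lyap}
\dot\Psi_1-2Dg[v]\le-(X+\nu)/10+2C\eps^{N_0}.
\end{equation}

To integrate \eqref{equ:lyap}, note that $\Psi_1$ is locally Lipschitz over some member. Indeed $|\partial_s\Psi_1|\le(a^2\mu)^{-1}$. Along a section $s\in[s_1,s_p]$ off the graphs, $D_q\Psi_1=D(\Psi_1(\cdot,s))-\psi_1Ds$. By (F1) this lies in the module generated by $1/a$ and $(|s_1|+|s_p|)/(a^3\mu)$, so Lemma~\ref{lem:test} bounds it by a single germ. Thus $\Psi_1(q,f(x))$ is locally Lipschitz in time along a motion. At almost every time when the level equals $\hat s_i$, we have $\dot f=D\hat s_i[v]$, and the derivative of $\Psi_1(q,f(x))$ is the quantity $\dot\Psi_1$ defined above. So \eqref{equ:lyap} holds almost everywhere. Since $\Psi_1-2g$ is bounded, integration and \eqref{equ:unif} give \eqref{equ:length}.

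For the last assertion, the motion eventually lies over $U$. It can change zone only finitely often after that, so $\xi$ has finite length.
\end{proof}

\section{Normal coordinates and excursions}\label{sec:normal}

We now prove Theorem~\ref{thm:flow}. Replace $x$ by $(x,1/t)\in\R^d$, with $d=J+1$. Add $x_d^3/3$ to $f_N$ and extend $\G_N$ by a diagonal entry $1$. The hypotheses persist, and now $t^{-1}\le|x|\le Ct^{-\gamma}$.

Suppose, for a contradiction, that $Q(x(t))$ is not flat and has arbitrarily large zeros. There are then an integer $M\ge1$ and times $t_j\to\infty$ such that $x_j=x(t_j)$ satisfies $|Q(x_j)|\ge|x_j|^M$.

\subsection{Choice of a graph}
This subsection follows \cite[\S3]{Ding} and does not use the equation. Fix a non-principal ultrafilter on $\mathbb N$. Statements and limits involving $j$ are understood along it.

Call a non-negative sequence \emph{short} if it is at most $C\dist(x_j,O^c)$ for some constant $C$ and some open set $O$ which contains no tail of the curve $x$. Such an $O$ omits the origin, so short sequences are $O(|x_j|)$. A sum of short sequences is short, and a short sequence is $o(d_j)$ whenever $d_j\ge0$ is not short. Taking $O=\{Q\neq0\}$ shows that $|x_j|^M$ is short.

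\begin{lemma}\label{lem:short}\hfill
\begin{enumerate}
\item Suppose an open set $O$ contains $y_j$ for every sequence $y_j$ such that $|y_j-x_j|$ is short. Then $O$ contains a tail of $x$.
\item There is no representation $x(t)=c(q(t))+a(q(t))\xi(t)$ for large $t$ in which $c$ and $a>0$ are semialgebraic, $q(t)$ tends to an ultrafilter, $\xi(t)$ converges, and $a(q(t_j))$ is short.
\end{enumerate}
\end{lemma}
\begin{proof}
If (1) failed, a point of $O^c$ nearest to $x_j$ would be at a short distance from it. For (2), choose $O$ containing no tail and $C$ with $a(q(t_j))\le C\dist(x_j,O^c)$. Let $\xi_\infty=\lim\xi(t)$. At $q=q(t_j)$, the ball with center $c+a\xi_\infty$ and radius $a/(2C)$ lies in $O$. This is a semialgebraic condition on $q$, so it holds at $q(t)$ for all large $t$. Then $O$ contains a tail of $x$, a contradiction.
\end{proof}

Let $k$ be the least dimension of a set $E$ containing points $y_j$ with $|y_j-x_j|$ short. If $k=0$, we may take $E=\{0\}$. In that case put $P=0$, $K=\R$ and $\Lo=\varnothing$, let $\Up$ be the positive reals, and ignore the variable $b$ below.

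Suppose $k\ge1$. We may take $E$ to be a smooth cell. Rotate the coordinates so that $T_{y_j}E\to\R^k\times\{0\}$, and let $\pi$ be the projection to $\R^k$. The part of $E$ where the tangent plane has slope less than $1$ is a union of finitely many smooth graphs over open sets and a set of dimension less than $k$. By minimality, $y_j$ lies on one of the graphs. So $y_j=P(b_j)$, where $P$ is defined on an open set $\Omega\subset\R^k$, $\pi P(b)=b$, $|DP|\le2$, and $DP(b_j)$ tends to the inclusion of $\R^k$.

Let $Z\subset\R^k$ be nonempty, closed and of dimension less than $k$. Write $d_Z=\dist(\cdot,Z)$. We claim that $d_Z(b_j)$ is not short. We may assume $Z\supset\partial\Omega$. Lifting a shortest segment from $b_j$ to $Z$ gives a point of $\overline{P(\Omega)}\cap\pi^{-1}(Z)$ within $2d_Z(b_j)$ of $y_j$. This set has dimension less than $k$, so the claim follows from minimality.

Therefore the sets containing $b_j$ form a generic ultrafilter $\fq$ on $\R^k$. Let $K$ be its field of germs. Divide the positive germs into
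\[
\Lo=\{l:\ l(b_j)\text{ is short}\},\qquad\Up=\{h:\ h(b_j)\text{ is not short}\}.
\]
Then $l/h\in\fo$ for $l\in\Lo$ and $h\in\Up$. The class $\Up$ contains the positive constants, every $d_Z$, and $|P|\ge|b|$. Since $|P(b_j)|=O(|x_j|)$, we have $|P|^M\in\Lo$.

Put
\[
\bar b(t)=\pi x(t),\qquad\delta(t)=|x(t)-P(\bar b(t))| .
\]
Let $y_j'$ be any sequence at a short distance from $x_j$. Then $|\pi y'_j-b_j|=o(d_Z(b_j))$ for every $Z$. Hence $\pi y'_j$ lies in the interior of any given member of $\fq$, and $|y'_j-P(\pi y'_j)|$ is short. By Lemma~\ref{lem:grad}, $h(\pi y'_j)/h(b_j)\to1$ for every positive $h\in K$. Apply Lemma~\ref{lem:short}(1) to the sets $\{y:\pi y\in A,\ |y-P(\pi y)|<\kappa h(\pi y)\}$, with $A\in\fq$ open, $h\in\Up$ and $\kappa>0$. We conclude that
\begin{equation}\label{equ:graph}
\bar b(t)\to\fq,\qquad\delta(t)=o\big(h(\bar b(t))\big)\ \text{ for all }h\in\Up
\end{equation}
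as $t\to\infty$ through all real values. Moreover $\delta(t_j)$ is short, and so is $l(\bar b(t_j))$ for $l\in\Lo$. These statements also hold when $k=0$.

\subsection{Three frames}
Fix $N_0>1/\gamma$ and $N=M+N_0+1$. From now on $f=f_N$ and $\G=\G_N$. Let $\fp$ be the filter on $\R^k\times\R$ generated by the sets
\begin{equation}\label{equ:p-sets}
\{(b,r):\ b\in A,\ l(b)<r<h(b)\},\qquad A\in\fq,\quad l\in\Lo\cup\{0\},\quad h\in\Up .
\end{equation}

\begin{lemma}[uniformity in real parameters]\label{lem:unif}
Let $S_\theta\subset\R^k\times\R$ be a semialgebraic family, with $\theta$ in a Euclidean space. There are $l^*\in\Lo\cup\{0\}$ and $h^*\in\Up$ such that each $S_\theta$ contains or is disjoint from a set
\[
\{(b,r):\ b\in A,\ \kappa l^*(b)<r<h^*(b)/\kappa\},
\]
where only $A\in\fq$ and $\kappa>0$ depend on $\theta$. In particular, $\fp$ is a generic ultrafilter.
\end{lemma}
\begin{proof}
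The family is described by the signs of finitely many polynomials $\sum_iQ_i(b,\theta)r^i$. As $\theta$ varies, the germs $Q_i(\cdot,\theta)$ stay in a finite-dimensional real subspace of $K$. Pairwise non-comparable nonzero germs are linearly independent. So the nonzero $Q_i(\cdot,\theta)$ have only finitely many orders of magnitude, and the same is true of the germs $|Q_i/Q_{i'}|^{1/(i'-i)}$ with $i\neq i'$. Let $l^*$ represent the largest of these orders in $\Lo$, and $h^*$ the smallest in $\Up$. Take $l^*=0$ or $h^*=1$ if there is none. For large $\kappa$ and a suitable $A$, each nonzero polynomial has a single dominant term on the displayed set, and so has constant sign there. The last assertion follows because every set \eqref{equ:p-sets} has interior points.
\end{proof}

The field $K$ is algebraic over $\R(b_1,\dots,b_k)$. Positive germs whose orders of magnitude are multiplicatively independent are algebraically independent, because distinct monomials in them are not comparable. Hence there are positive $l_1,\dots,l_{k'}\in K$, with $k'\le k$, such that every positive germ is comparable to $l^\theta=\prod l_i^{\theta_i}$ for some $\theta\in\mathbb Q^{k'}$. Put
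\[
\eta_\theta=\textstyle\sum_i\theta_i\,dl_i/l_i .
\]
This closed one-form is linear in $\theta$ and makes sense for real $\theta$. We use three frames, all with $c=P(b)$.
\begin{itemize}
\item The \emph{ball frame} of radius $l$, where $l\in\Lo$ and $l\ge|P|^M$. It has ultrafilter $\fq$, radius $a=l$, and $D_i=\partial_{b_i}$.
\item The \emph{sphere frame}. It has ultrafilter $\fp$, radius $a=r$, and the coordinate vector fields. Its fiber consists of the unit vectors orthogonal to the image of $\G(P)DP$.
\item The \emph{core frame} of slope $\theta$. It has ultrafilter $\fp$, radius $a=r$, and $D_i=\partial_{b_i}+r\,\eta_\theta(\partial_{b_i})\,\partial_r$. These fields commute because $\eta_\theta$ is closed.
\end{itemize}
The core frame describes all the ball frames of radius $l=\kappa l^\theta$, $\kappa>0$, at once: a motion in such a ball frame becomes a motion in the core frame on setting $r=l(b)$.

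Let us check Definition~\ref{def:frame}. In the ball frame, (F1) follows from Lemma~\ref{lem:grad} and $l/d_Z\in\fo$. At $\fp$, the germs $r/d_Z$, $l/r$ and $r/h$ lie in $\fo$ for all $Z$, all $l\in\Lo$ and all $h\in\Up$. By Lemma~\ref{lem:grad}, $l$ and $h$ change by a factor $1+o(1)$ over distance $r$. So any given member of $\fp$ contains the ball of radius $r/2$ about $(b,r)$, for all $(b,r)$ in a smaller member. Lemma~\ref{lem:grad} in $\R^{k+1}$ now gives (F1) for the sphere frame. It also gives (F1) for the core frames, because $r\eta_\theta\in\fo$. Condition (F2) holds since $\pi P(b)=b$ and $DP$, $Dl$ and $r\eta_\theta$ are bounded. Condition (F3) holds since $\eps\le2|P|$ and $a\ge|P|^M$, or $\eps=a$ when $k=0$.

\begin{lemma}[coordinates along the curve]\label{lem:coord}
The following hold for large $t$.
\begin{enumerate}
\item There is a continuous $b(t)$, which is $C^1$ where $\delta>0$, such that $|b-\bar b|=o(\delta)$ and $x-P(b)$ is orthogonal to the image of $\G(P(b))DP(b)$. In particular $\rho:=|x-P(b)|=(1+o(1))\delta$.
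\item Let $l\in\Lo$ with $l\ge|P|^M$. Whenever $\delta<\frac32l(\bar b)$, there is a unique $b_l$ with $|b_l-\bar b|\le l(\bar b)$ such that $(x-P(b_l))/l(b_l)$ lies in the fiber of the ball frame. It is $C^1$ in $t$, and $|b_l-\bar b|=o(l(\bar b))$.
\item We have $b(t)\to\fq$ and $b_l(t)\to\fq$. If $\rho=l(b)$, then $b_l=b$.
\end{enumerate}
\end{lemma}
\begin{proof}
The equations for $b$ and $b_l$ are $\Xi=0$ and $\Xi_l=0$, where
\[
\Xi(b)=DP^{\mathsf T}\G(P)^{\mathsf T}(x-P),\qquad\Xi_l(b)=\Xi(b)+\tfrac12\big(|x-P|^2/l-l\big)\nabla l .
\]
Consider them on the ball about $\bar b$ of radius $\varrho=\delta$ and $\varrho=l(\bar b)$ respectively. By \eqref{equ:graph}, $\varrho=o(d_Z(\bar b))$ for every $Z$, so this ball eventually lies in any given member of $\fq$. On it, $DP$ tends to the inclusion and $\G(P)\to\Id$. By Lemma~\ref{lem:grad}, also $l/l(\bar b)\to1$, and $\varrho D^2P$, $\nabla l$ and $l\nabla^2l$ tend to zero. Thus each map has differential $-\Id+o(1)$ on its ball. Its value at $\bar b$ is $o(\varrho)$, since $\pi(x-P(\bar b))=0$. The contraction principle gives a unique zero, at distance $o(\varrho)$ from $\bar b$. The implicit function theorem gives its regularity. When $\delta=0$ put $b=\bar b$. Finally, if $\rho=l(b)$, then $\Xi_l(b)=0$, and uniqueness gives $b_l=b$.
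\end{proof}

In these coordinates $\eps$ is comparable to $|x|$, so $\int\eps^{N_0}dt<\infty$. If $a\ge|P|^M$, or if $k=0$, then $a\eps^{N_0}\ge C^{-1}t^{-M-N_0}$. By the choice of $N$, the inequality in \eqref{equ:state} then holds for large $t$. So $x(t)$ defines a motion in the ball frame with $q=b_l$ at the times in (2). It also defines a motion in the sphere frame with $q=(b,\rho)$, whenever $\rho\ge|P(b)|^M$ and $q$ lies in the domain of that frame.

\subsection{Excursions}
Suppose first that $\delta=O(l(\bar b))$ for some $l\in\Lo$. Enlarging $l$, we may assume $\delta\le l(\bar b)$ and $l\ge|P|^M$. By Proposition~\ref{pro:length} in the ball frame, $(x-P(b_l))/l(b_l)$ converges. This contradicts Lemma~\ref{lem:short}(2). Therefore
\begin{equation}\label{equ:limsup}
\limsup_{t\to\infty}\rho/l(b)=\infty\quad\text{for all }l\in\Lo .
\end{equation}
The remaining step is to replace the upper limit by a limit.

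\begin{proposition}[no returning excursions]\label{pro:exc}
For every $l\in\Lo$ we have $\rho/l(b)\to\infty$.
\end{proposition}
\begin{proof}
Otherwise $k\ge1$, and there is $l_0\in\Lo$ such that $\rho\le l_0(b)$ at arbitrarily large times. Let $s_i$ and $\Delta_i$ refer to the sphere frame. Let $s^\theta_{i'}$ be the exceptional levels of the core frame of slope $\theta\in\mathbb Q^{k'}$. There are only countably many of these. So we can choose $\lambda$ in \eqref{equ:chi} such that, for every wide gap, every rational $\theta$ and every $i'$,
\begin{equation}\label{equ:lambda}
|\chi_i-s_{i'}^\theta|/r^2\notin\fo\Delta_i .
\end{equation}
This fixes the zones of the sphere frame and the member $U\in\fp$ of Proposition~\ref{pro:length}.

\medskip\noindent\textbf{Step 1.} \emph{Extending barriers to the core.} For a germ $\sigma$ at $\fp$, write $v_\sigma=(v_\sigma^b,v_\sigma^r)$ in the sphere frame, and put
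\[
\omega_\theta(\sigma)=v_\sigma^r/r-\eta_\theta[v_\sigma^b].
\]
This is the derivative of $\log(r/l^\theta)$ along $v_\sigma$. Call $\chi_i$ \emph{turning} for $\theta$ if the reference levels $\sigma_-$ and $\sigma_+$ of the zones just below and just above it satisfy
\[
\omega_\theta(\sigma_-)\le0\le\omega_\theta(\sigma_+).
\]
We claim that a turning $\chi=\chi_i$ is also a barrier in the core frame of slope $\theta$.

By \eqref{equ:wide}, $(\sigma_+-\sigma_-)/r^2\in\cO\Delta_i$. By \eqref{equ:sig} and $r\eta_\theta\in\fo$, each difference $\omega_\theta(\chi)-\omega_\theta(\sigma_\pm)$ lies in $\cO\Delta_i$. The sign condition then gives $\omega_\theta(\chi)\in\cO\Delta_i$.

Let $\hat v$ be the vector $v_\chi$ computed in the core frame, regarded as a tangent vector to $\R^{k+1}$. The difference $y=\hat v-v_\chi$ satisfies $\B(y,\cdot)=0$ on the span of the core vector fields. It is also congruent to $(0,-r\omega_\theta(\chi))$ modulo this span. Coercivity of $\B$ gives $|y|\le Cr|\omega_\theta(\chi)|$. By \eqref{equ:II} and \eqref{equ:wide}, the module of $\chi$ in the core frame satisfies
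\[
I(\hat v)\subset I_\chi+\fo\,|y|/r\subset\fo\Delta_i .
\]
By \eqref{equ:lambda} and Lemma~\ref{lem:sard}, $X\ge C^{-1}\Delta_i$ on the level $\chi$ of the core frame. Corollary~\ref{cor:bar} proves the claim.

\medskip\noindent\textbf{Step 2.} \emph{Choosing the core radius.} Consider the following finitely many families of sets of $(b,r)$:
\begin{itemize}
\item the set $U$;
\item for each reference level $\sigma$, the three sets on which $\omega_\theta(\sigma)$ has a given sign;
\item for each $\chi_i$, the set over which all core states of slope $\theta$ and level $\chi_i$ satisfy $\dot f<D\chi_i[v]$.
\end{itemize}
They depend semialgebraically on $\theta\in\R^{k'}$. Lemma~\ref{lem:unif} gives $l^*$ and $h^*$ that serve for all of them. Only now do we fix $\theta$, choosing it rational with $l^\theta$ comparable to $\max\{l^*,l_0,|P|^M\}$. Put $l=\kappa l^\theta\in\Lo$, with $\kappa$ so large that $l>\max\{l_0,|P|^M\}$ and the following holds. Each of the above sets that belongs to $\fp$ contains a region
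\[
\{(b,r):\ b\in A,\ l(b)\le r<h(b)\},\qquad A\in\fq,\quad h\in\Up .
\]
By \eqref{equ:graph}, for large $t$ this region contains $(b,\rho)$ if $\rho\ge l(b)$, and it contains $(b_l,l(b_l))$ if $\rho\le l(b)$.

Let $\chi$ be turning, and define
\[
\Lambda_\chi(t)=\begin{cases}f(x)-\chi(b,\rho)&\text{if }\rho\ge l(b),\\ f(x)-\chi(b_l,l(b_l))&\text{if }\rho\le l(b).\end{cases}
\]
By Lemma~\ref{lem:coord}(3) this function is continuous. At a late zero, each of the two $C^1$ expressions that applies there has negative derivative, because $\chi$ is a barrier in both frames. So $\Lambda_\chi$ is positive just before each late zero and negative just after it. Hence it has no zeros for large $t$.

\medskip\noindent\textbf{Step 3.} \emph{A large excursion meets a turning barrier.} Let $T>0$. By \eqref{equ:limsup} and the choice of $l_0$, there are arbitrarily late times $\tau_1<\tau_2<\tau_3$ such that $\log(\rho/l(b))$ is non-negative on $[\tau_1,\tau_3]$, vanishes at the endpoints, and equals $T$ at $\tau_2$. On this interval we have a motion in the sphere frame over $U$. It passes through the zones in descending order, spending one time interval in each zone that it visits. In the zone with reference level $\sigma$,
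\[
\frac{d}{dt}\log\frac{\rho}{l(b)}=\omega_\theta(\sigma)+O\Big(\frac{|q'-v_\sigma|}{\rho}\Big).
\]
By \eqref{equ:length}, the integral of the error is bounded independently of the excursion. By Step 2, $\omega_\theta(\sigma)$ has along the motion the same sign as its germ.

Fix $T$ larger than the sum of these bounds over all zones. Then the motion visits a zone with $\omega_\theta(\sigma)>0$ before $\tau_2$, and a zone with $\omega_\theta(\sigma)<0$ after $\tau_2$. The second zone is lower than the first, so some barrier $\chi$ between them is turning. Thus $\Lambda_\chi$ vanishes somewhere in $[\tau_1,\tau_3]$. Since there are only finitely many barriers, this contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
By Proposition~\ref{pro:exc} and \eqref{equ:graph}, $(b(t),\rho(t))\to\fp$. This includes the case $k=0$, where $\rho=|x|>0$. So a whole tail of $x$ is a motion in the sphere frame. By Proposition~\ref{pro:length}, $(x-P(b))/\rho$ converges. Since $\rho(t_j)$ is short, this contradicts Lemma~\ref{lem:short}(2).
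\end{proof}

\appendix
\section{Tools}\label{sec:A}

The next lemma and its proof are taken from \cite[Lemma 2.2]{Ding}.

\begin{lemma}[relative gradient bound]\label{lem:grad}
Let $g$ be a semialgebraic function on $\R^e$, with $e\ge1$. There are a nonempty closed semialgebraic set $Z$ of dimension less than $e$ and a constant $C$ such that $g$ is $C^2$ off $Z$ and $d_Z|\nabla g|\le C|g|$ there.
\end{lemma}
\begin{proof}
Choose $Z$ so that, on each component of its complement, $g$ is $C^2$ and the functions $g$, $\partial_ig$ and $g\,\partial_i^2g-(\partial_ig)^2$ have constant signs. Components where $g=0$ are trivial. On the others, $|\partial_ig/g|$ is monotone along segments parallel to the $i$th axis. So between $q$ and one of the points $q\pm\frac12d_Z(q)e_i$, the function $|g|$ changes by a factor at least $\exp\big(\frac12d_Z|\partial_ig/g|(q)\big)$. If the exponent were unbounded, semialgebraic choice would give a semialgebraic function of $T$ exceeding $e^T$ for all large $T$. This is impossible.
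\end{proof}

In the next lemma, derivatives are taken in space and time and include those of order zero.

\begin{lemma}[linear estimate]\label{lem:linear}
Let $\mathcal D$ be $\partial_t^2-m\partial_t+\cL$ or $\partial_t-\cL$, and let $\alpha>0$. Let $y$ be a smooth section on $\Sigma\times[t_0,\infty)$, $t_0\ge1$, each of whose derivatives is bounded. If each derivative of $\mathcal Dy$ is $O(t^{-\alpha})$, then so is each derivative of $y'$.
\end{lemma}
\begin{proof}
Expand $y$ in eigensections of $\cL$. On the $i$th coefficient $y_i$, the operator $\mathcal D$ is a product of one or two factors $\partial_t-z$, with $|z|\le C(1+|\lambda_i|)$. If $\lambda_i=0$, exactly one factor is $\partial_t$. All other roots satisfy $|\operatorname{Re}z|\ge\kappa$ for a fixed $\kappa>0$, since $m\neq0$ and $\lambda_i\to-\infty$. For such a root, a bounded solution of $(\partial_t-z)g=h$ satisfies
\[
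|g(t)|\le e^{-\kappa(t-t_0)}|g(t_0)|+\int_{t_0}^\infty e^{-\kappa|t-\tau|}|h(\tau)|\,d\tau .
\]
The coefficients of $\partial_t^j\mathcal Dy$ are at most $C_{j,k}(1+|\lambda_i|)^{-k}t^{-\alpha}$ for every $k$, and those of $\partial_t^jy(t_0)$ also decay faster than every power of $|\lambda_i|$. Applying the inequality at most twice gives $|\partial_t^{j+1}y_i|\le C_{j,k}(1+|\lambda_i|)^{-k}t^{-\alpha}$ for all $j$ and $k$. The result follows from Weyl's law, elliptic estimates and the Sobolev embedding.
\end{proof}

\section{Examples}\label{sec:B}

Let $\Sigma$ be a circle of length one and $F=\frac12|\slashed\nabla u|^2+W(u)$, so that $\cM(u)=\Delta u-\nabla W(u)$. All solutions below are constant in $\omega$.

\begin{proof}[Proof of Proposition~\ref{pro:sharp}]
For the parabolic example in (1), take $u=(z,y)\in\R\times\mathbb C$ and
\[
W=\tfrac13z^3+\tfrac12|y|^2,\qquad b_1(u)\cdot(\zeta,\eta)=(0,\mathbf iz\eta).
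\]
Equation \eqref{equ:p} becomes $z'=-z^2$, $y'=-(1+\mathbf iz)y$. It has the solution $z=1/t$, $y=e^{-t-\mathbf i\log t}$, for which $\operatorname{Re}y=e^{-t}\cos\log t$.

For the elliptic example, take $u=(z,y)\in\R^2$, $m=-2$, $N_1=0$ and $W=\frac12z^4-\frac23z^3-y^2$. Equation \eqref{equ:e} becomes $z''+2z'=2z^3-2z^2$, $y''+2y'+2y=0$. It has the solution $z=1/t$, $y=e^{-t}\cos t$.

For (2), choose a smooth $\varphi$ supported in $(3/4,5/4)$ with $\varphi(1)=1$, and put
\[
y_0(z)=\sum_{j\ge1}(-1)^j\vartheta(2^j)\,\varphi(2^jz).
\]
The supports of the terms are disjoint and $\vartheta$ is flat, so $y_0$ is smooth and vanishes to infinite order at $0$. The same is true of $g(z)=y_0'(z)-y_0(z)/z^2$. Take $u=(z,y)\in\R^2$, $W=\frac13z^3+\frac12y^2$ and $b_1(u)\cdot(\zeta,\eta)=(0,g(z)\zeta)$. Equation \eqref{equ:p} becomes $z'=-z^2$, $y'=-y-g(z)z^2$. It has the solution $z=1/t$, $y=y_0(1/t)$, which takes the required values.
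\end{proof}

Finally we justify Remark~\ref{rmk}(2). Take $N_2=0$ and $W=\frac14(y^2+z^2)^2+\frac14z^4$ on $\R^2$. In polar coordinates $(y,z)=(r\cos\theta,r\sin\theta)$, equation \eqref{equ:p} reads
\[
r'=-r^3(1+\sin^4\theta),\qquad\theta'=-r^2\sin^3\theta\cos\theta .
\]
Let $0<\theta(1)<\pi/4$. Then $r^{-2}$ is comparable to $t$, so $\theta$ decreases to $0$. It follows that $r\sim(2t)^{-1/2}$ and $(\theta^{-2})'\sim1/t$. Hence $r_1=y\sim(2t)^{-1/2}$ and $r_2=z\sim(2t\log t)^{-1/2}$.

\begin{thebibliography}{DJK2}
\bibitem[AS]{AS} D. Adams and L. Simon, \emph{Rates of asymptotic convergence near isolated singularities of geometric extrema}, Indiana Univ. Math. J. \textbf{37} (1988), 225--254.
\bibitem[Arn]{Arn} V. I. Arnold, \emph{Arnold's problems}, Springer and PHASIS, 2004.
\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem[Car]{Carr} J. Carr, \emph{Applications of centre manifold theory}, Springer, 1981.
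\bibitem[CCR]{CCR} A. Carlotto, O. Chodosh and Y. A. Rubinstein, \emph{Slowly converging Yamabe flows}, Geom. Topol. \textbf{19} (2015), 1523--1568.
\bibitem[CH1]{CH1} B. Choi and P.-K. Hung, \emph{Asymptotics for slowly converging evolution equations}, arXiv:2304.02254.
\bibitem[CH2]{CH2} B. Choi and P.-K. Hung, \emph{Thom's gradient conjecture for nonlinear evolution equations}, arXiv:2405.17510.
\bibitem[CM]{CM} T. H. Colding and W. P. Minicozzi II, \emph{Arnold-Thom gradient conjecture for the arrival time}, Comm. Pure Appl. Math. \textbf{72} (2019), 1548--1577.
\bibitem[CT]{CT} M. Carducci and G. Tortone, \emph{The sharp condition for slow convergence in geometric variational problems}, arXiv:2612.50369.
\bibitem[Din]{Ding} Y. Ding, \emph{Non-oscillation of real analytic gradient trajectories}, arXiv:2612.21513.
\bibitem[DJK1]{DJK1} T. Do, A. Jentzen and B. Kuckuck, \emph{On the gradient conjecture at infinity: finite spherical length for gradient trajectories of definable potentials}, arXiv:2610.29211.
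\bibitem[DJK2]{DJK2} T. Do, A. Jentzen and B. Kuckuck, \emph{Non-oscillation of gradient trajectories for definable potentials}, arXiv:2612.33902.
\bibitem[KMP]{KMP} K. Kurdyka, T. Mostowski and A. Parusi\'nski, \emph{Proof of the gradient conjecture of R.~Thom}, Ann. of Math. \textbf{152} (2000), 763--792.
\bibitem[Kur]{Kur} K. Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier \textbf{48} (1998), 769--783.
\bibitem[Li]{Li} Y. Li, \emph{Parametrization of ancient Ricci flows with smooth compact tangent shrinkers}, arXiv:2610.30939.
\bibitem[Sim]{Sim} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.
\bibitem[vdD]{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\end{thebibliography}

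\end{document}
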